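\documentclass{article}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\zc}{z_{\mathrm{c}}}

\begin{document}

\title{Rapid Mixing of the Edge Dynamics on Labeled and Unlabeled Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1996, Denise, Vasconcellos, and Welsh proposed to generate a random planar graph by repeatedly choosing a pair of vertices, deleting the edge between them if it is present, and adding it otherwise, provided that the graph stays planar. We prove that this Markov chain \emph{mixes in polynomial time} from every initial graph. We prove the same for its Metropolis version on \emph{unlabeled} planar graphs, whose stationary distribution is uniform on isomorphism classes. The proofs combine the decomposition of graphs by connectivity, a coupling of random three-connected planar graphs of consecutive sizes, and a recursion over scales.\\
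\begin{small}\textit{Keywords:}
planar graphs, unlabeled graphs, Markov chains, mixing time, random generation, three-connected components
\end{small}
\end{abstract}

\section{Introduction and results}

The decomposition by connectivity reduces questions about a class of graphs to questions about its blocks and its three-connected components. Bodirsky, Fusy, Kang, and Vigerske~\cite{BFKV} used it to count unlabeled outerplanar graphs, as a test case for planar graphs, and Gim\'enez and Noy~\cite{GN} used it to count labeled planar graphs. The method is less suited to \emph{dynamical} questions, because a single new edge can merge arbitrarily many parts of the decomposition. One such question is as old as the study of random planar graphs. Denise, Vasconcellos, and Welsh~\cite{DVW} introduced a Markov chain that adds and deletes single edges and converges to the uniform distribution on planar graphs. They used it for experiments, but its speed of convergence was left open. The problem is recalled in~\cite{BGK,Fusy}, and to our knowledge no polynomial bound has been proved.

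In this paper we show that the chain mixes in polynomial time, and that the same is true of the corresponding chain on unlabeled planar graphs.

We first recall some related work. Typical properties of labeled planar graphs were derived by McDiarmid, Steger, and Welsh~\cite{MSW} and in~\cite{GN,GNR}. Exact samplers that avoid Markov chains are due to Bodirsky, Gr\"opl, and Kang~\cite{BGK} and to Fusy~\cite{Fusy}. For unlabeled planar graphs the symmetries are a serious obstacle; see~\cite{BFKV} and the recent enumeration of the cubic case by Stufler~\cite{Stufler}.

Polynomial mixing is known for several other local chains. Edge flips on triangulations of a polygon were treated by Molloy, Reed, and Steiger~\cite{MRS} and by McShine and Tetali~\cite{MT}. Edge flips on quadrangulations were treated by Caraceni and Stauffer~\cite{CS1}, and edge rotations on planar maps by Caraceni~\cite{Car}. In all these cases the objects are embedded and are in bijection with simple families of trees. Forests can be sampled by local moves because they are the independent sets of a matroid~\cite{ALOV}. Planar graphs have neither of these two features.

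Let $n\geq5$. The \emph{edge dynamics} of~\cite{DVW} is the following Markov chain on the simple planar graphs with vertex set $\{1,\ldots,n\}$. In the state $G$, choose a pair of vertices uniformly at random. Let $G'$ be obtained by deleting the edge between them if it is present, and by adding it otherwise. Move to $G'$ if $G'$ is planar, and stay at $G$ if it is not. In the \emph{unlabeled edge dynamics} a planar proposal $G'$ is accepted with probability $\min\{1,|\Aut G'|/|\Aut G|\}$, and only the isomorphism class of the state is recorded. Both chains have symmetric transition matrices. Their stationary distributions are therefore uniform, on labeled and on unlabeled planar graphs respectively.

From~\cite{CS1} we take the idea of connecting two random objects by shrinking one of them while the other grows. There it rests on an exact growth process, which we do not have for planar graphs. We construct instead a way to dismantle a planar graph edge by edge, such that no intermediate graph is used more than polynomially often, relative to its weight. Three-connected components are dismantled by an exact coupling. Pieces with more than $n^{4/5}$ vertices that hang on one or two vertices are so rare that all of them can be removed without distorting the distribution. Smaller pieces are handled recursively. Each level of the recursion loses a polynomial factor in its own size, and since the sizes decrease doubly exponentially, the total loss is polynomial.

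\paragraph*{Contributions.}
Our first result answers the question left open in~\cite{DVW}.

\begin{thm}\label{thm:labeled}
There is a constant $C$ such that, for all $n\geq5$, all $0<\varepsilon<1/2$, and every initial graph, the distribution of the edge dynamics after at least $n^{C}\log(1/\varepsilon)$ transitions is within total variation distance $\varepsilon$ of the uniform distribution on labeled planar graphs with $n$ vertices.
\end{thm}

The proof uses no asymptotic formula for the number of planar graphs, and it applies to isomorphism classes as well.

\begin{thm}\label{thm:unlabeled}
There is a constant $C$ such that, for all $n\geq5$, all $0<\varepsilon<1/2$, and every initial graph, the distribution of the unlabeled edge dynamics after at least $n^{C}\log(1/\varepsilon)$ transitions is within total variation distance $\varepsilon$ of the uniform distribution on unlabeled planar graphs with $n$ vertices.
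\end{thm}

A transition of either chain can be carried out in polynomial time (Section~\ref{sub:chains}), so both chains are polynomial-time almost uniform samplers. Behind the two theorems is an isoperimetric inequality.

\begin{thm}\label{thm:expansion}
There is a constant $C$ with the following property. If a set $\mathcal S$ contains at most half of the labeled (respectively unlabeled) planar graphs with $n\geq5$ vertices, then at least $n^{-C}|\mathcal S|$ of its members can be turned into a planar graph outside $\mathcal S$ by adding or deleting one edge.
\end{thm}

The exponents that the proof yields are large, and we do not compute them.

\paragraph*{Outline.}
Section~\ref{sec:prelim} fixes the weights and the elementary operations, and recalls the decomposition by connectivity. Section~\ref{sec:cores} shows how to shrink a random three-connected planar graph. Section~\ref{sec:weight} chooses the weight per vertex and proves that large pieces are rare. Section~\ref{sec:dismantling} constructs the dismantling, and Section~\ref{sec:mixing} derives the three theorems from it.

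\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $|G|$ is the number of vertices of $G$. Sums over graphs run over isomorphism classes unless we say otherwise. All implied constants are absolute. In bounds of the form $m^{O(1)}$ we assume $m\geq2$.

\subsection{Weights}

We treat both chains at once. Put $\theta=1$ in the labeled case and $\theta=0$ in the unlabeled case. For $t>0$, the \emph{weight} of a graph $G$, possibly with distinguished vertices, is
\[
w(G):=t^{\mathrm{size}(G)}\,|\Aut G|^{-\theta}.
\]
Automorphisms must fix the distinguished vertices. The size is the number of vertices, except for the networks defined below. The total weight of a class is its exponential generating function if $\theta=1$, and its ordinary generating function if $\theta=0$. In both cases we have the usual product rule: if every member of a class can be glued together in a prescribed way from members of other classes, with sizes adding up, then its total weight is at most the product of theirs.

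For disjoint unions we have $w(G\sqcup H)\leq w(G)w(H)$. Conversely, let $\mathcal P$ be a set of pairs $(G,H)$ with $G\sqcup H\cong X$. If there are at most $q$ ways to split the components of a fixed copy of $X$ into two parts that form a pair in $\mathcal P$, then
\begin{equation}\label{eq:split}
\sum_{(G,H)\in\mathcal P}w(G)w(H)\leq q\,w(X).
\end{equation}
From Section~\ref{sec:dismantling} on, $t$ is a number $\rho\leq1$ that is bounded below by a positive absolute constant.

\subsection{Walks and modifications}

\begin{terminology}[step, walk, modification]
A \emph{step} adds or deletes one edge or one isolated vertex. A \emph{walk} is a sequence of planar graphs in which consecutive graphs differ by a step. A graph $Y$ is a \emph{modification} of $X$ if it is obtained from $X$ by a bounded number of the following operations: a step, the deletion of a vertex with its edges, and the identification of two vertices. After an identification, loops are dropped and parallel edges are merged. The bound on the number of operations is an absolute constant.
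\end{terminology}

The relation is not symmetric, since a vertex can be split in exponentially many ways.

\begin{lem}[modifications]\label{lem:mod}
Let $t\leq1$ be bounded below by a positive absolute constant. A graph $X$ with at most $m$ vertices has $m^{O(1)}$ modifications $Y$, and each satisfies $w(Y)\leq m^{O(1)}w(X)$.
\end{lem}

\begin{proof}
The operations are specified by a bounded number of vertices. The automorphisms of $X$ that fix these vertices form a subgroup of index $m^{O(1)}$, and this subgroup acts faithfully on $Y$.
\end{proof}

\begin{lem}[contracting and detaching]\label{lem:walks}
Let $X$ be a planar graph.
\begin{enumerate}
\item[(1)] For every edge $uv$ there is a walk of length at most $2\deg v$ from $X$ to $X/uv$. It adds no vertex, and $X/uv$ is a modification of each of its graphs.
\item[(2)] Let $X$ be the union of two edge-disjoint graphs $X_1$ and $X_2$ with one or two common vertices. If there are two common vertices $u,v$, assume that $X_1+uv$ and $X_2+uv$ are planar. Then there is a walk of length $O(|X|)$ from $X$ to $X_1\sqcup X_2$. Its graphs have at most $|X|+2$ vertices, and $X$ is a modification of each of them.
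\end{enumerate}
In both walks, each graph has at most one component more than the last graph.
\end{lem}

\begin{proof}
(1) Embed $X$ in the plane, and let $v_1,\ldots,v_d$ be the other neighbors of $v$, in cyclic order starting after $u$. For $i=1,\ldots,d$, add the edge $uv_i$ if it is absent, and then delete $vv_i$. When $v_i$ is treated, the edges $vu$ and $vv_i$ are consecutive at $v$, so $u$ and $v_i$ lie on a common face and planarity is preserved. Finally delete $uv$ and then $v$. As long as $v$ is present, identifying $u$ with $v$ gives $X/uv$.

(2) In $X_1\sqcup X_2$, join the two copies of each common vertex by an edge. The result is planar, since $X_1$ and $X_2$ can be drawn with the common vertices on the outer face. Contract the new edges by (1), and reverse the walk.
\end{proof}

\subsection{Decomposition by connectivity}

\begin{terminology}[decoration, network, decorated core]
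A \emph{vertex decoration} is a connected planar graph with a root vertex. A \emph{network} is a connected graph with two distinguished vertices, its \emph{poles}, that satisfies two conditions: it stays planar when the poles are made adjacent, and every component of its \emph{interior} (the graph without the poles) has a neighbor at both poles. The size of a network is the number of its interior vertices. Networks and vertex decorations are called \emph{decorations}; the single edge and the single vertex are the \emph{trivial} ones. A \emph{decorated core} is obtained from a three-connected planar graph, the \emph{core}, by attaching a vertex decoration at every vertex and replacing every edge by a network.
\end{terminology}

A network is \emph{prime} if its poles are not adjacent and its interior is non-empty and connected. Every network consists of an optional edge between the poles and a collection of prime networks in parallel, not both absent.

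Every vertex decoration consists of its root and a collection of \emph{branches}, one for each component that remains when the root is deleted. The size of a branch is the size of this component. After a neighbor $v$ of the root is chosen in a branch, the branch splits into a vertex decoration at $v$ and a network with adjacent poles, namely the root and $v$.

The next statement is Trakhtenbrot's decomposition of networks~\cite{Trakh,Walsh}, applied to the block that contains an added edge between the poles.

\begin{lem}[prime networks]\label{lem:prime}
A prime network is of one of two types. A \emph{series} network consists of two networks joined at a pole, with a vertex decoration at the junction. A \emph{polyhedral} network becomes a decorated core when its poles are joined by an edge; this edge belongs to the core, and the edge and its ends have trivial decorations.
\end{lem}

Let $R(x,y)$ be the sum of $x^{v-2}y^{e-1}$ over all rooted three-connected planar maps, where $v$ and $e$ are the numbers of vertices and edges. By a theorem of Mullin and Schellenberg~\cite{MS}, in the form given in~\cite{BGW},
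\begin{equation}\label{eq:MS}
R(x,y)=\frac{y}{1+xy}+\frac{y}{1+y}-y-\frac{V(1+V)^2}{(1+U+V)^3},\qquad U=xy(1+V)^2,\quad V=y(1+U)^2 .
\end{equation}

\subsection{Markov chains}\label{sub:chains}

The chosen pair of vertices has the same stabilizer in $\Aut G$ and in $\Aut G'$. Hence $|\Aut G'|/|\Aut G|$ is the ratio of the sizes of its two orbits. This ratio is at least $n^{-2}$, and it can be computed by isomorphism tests for planar graphs~\cite{HW}. In particular, every possible transition of either chain has probability at least $n^{-4}$.

For a reversible chain $(X_s)$ started from its stationary distribution $\pi$, put $\Dir(f):=\E|f(X_0)-f(X_1)|$. Suppose that
\begin{equation}\label{eq:poincare}
\E|f(G)-f(G')|\leq\kappa\,\Dir(f)\qquad\text{for all real functions }f,
\end{equation}
where $G$ and $G'$ are independent with distribution $\pi$. Taking indicator functions shows that the conductance is at least $1/(2\kappa)$. By the inequality of Sinclair and Jerrum~\cite{SJ}, the second largest eigenvalue is then at most $1-1/(8\kappa^2)$.

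\section{Shrinking three-connected planar graphs}\label{sec:cores}

We encode three-connected planar graphs by binary trees, and we shrink the trees leaf by leaf. Couplings of this kind go back to Luczak and Winkler~\cite{LW}. Fleurat~\cite{Fleurat} extended them to log-concave offspring distributions, and Caraceni and Stauffer~\cite{CS2} transported them to maps through closure bijections. We claim no novelty for the ideas of this section, but we prove the weighted statements that we need.

\subsection{The closure of a binary tree}

A \emph{binary tree} is a non-empty plane tree whose nodes may carry \emph{stems} (half-edges), such that every node has degree three when stems are counted. Its nodes are colored black and white, with adjacent nodes of different colors. A tree with $i$ black and $j$ white nodes has $i+j+2$ stems, and $j\leq2i+1$. An \emph{irreducible dissection} is a simple plane map whose outer face is bounded by a hexagon, whose inner faces are quadrangles, and in which every 4-cycle bounds a face.

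Fusy, Poulalhon, and Schaeffer~\cite{FPS} proved that the following \emph{closure} is a bijection from binary trees to properly two-colored irreducible dissections with at least one inner vertex. Walk around the tree. Whenever a stem is followed by three sides of edges, attach it to the end of the third side, so that a quadrangle is closed. When this is no longer possible, attach the remaining stems to a surrounding hexagon such that all inner faces are quadrangles.

It is convenient to describe the result by heights. Repeat the walk around the tree periodically. Give the corners heights that increase by $2$ across a stem and decrease by $1$ along a side of an edge, with even heights at the black nodes. One turn increases the height by $6$. Call the vertices of the hexagon $o_h$, $h\in\mathbb Z/6\mathbb Z$. For a corner $c$ and a number $h$ below its height, let $c[h]$ be the node at the first later corner of height $h$, and let $c[h]:=o_h$ if there is no such corner.

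Closing a quadrangle replaces a stem and three sides by one side, which has the same total increment $-1$. Hence the inner faces correspond to the stems as follows. If a stem at the node $a$ is followed by a corner $c$ of height $h$, then it is attached to $c[h-3]$, and its face is
\begin{equation}\label{eq:face}
\bigl(a,\ c[h-1],\ c[h-2],\ c[h-3]\bigr).
\end{equation}

For a binary tree $T$, let $P(T)$ be the graph on the black vertices of the closure whose edges are the black diagonals of the inner faces. It has $i+3$ vertices and $i+j+2$ edges. Let $K(T)$ be obtained from $P(T)$ by adding a triangle $r_1r_3r_5$ and joining each $r_h$ to $o_{h-1}$ and $o_{h+1}$. We call these three vertices and nine edges the \emph{cap}.

\begin{lem}[cores and trees]\label{lem:cores}
\begin{enumerate}
\item[(1)] The graph $K(T)$ is simple, planar, and three-connected. Together with the triangle $r_1r_3r_5$, which bounds a face, it determines $T$ up to reflection.
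\item[(2)] Every three-connected planar graph is obtained from some $P(T)$ by adding two edges, where $T$ has at least one black node. This construction gives an injection from rooted three-connected planar maps to binary trees with a marked black vertex on the hexagon.
\end{enumerate}
\end{lem}

\begin{proof}
We use the following classical fact~\cite{Tutte,MS}. Taking black diagonals is a bijection from the simple two-colored quadrangulations with at least eight vertices in which every 4-cycle bounds a face to the three-connected planar maps.

(1) Outside the hexagon draw a second hexagon with vertices $r_h$, join $r_h$ to $o_h$ for all $h$, and add a vertex adjacent to $r_1,r_3,r_5$. This gives a quadrangulation whose black diagonals form $K(T)$. No new vertex has two neighbors on the first hexagon, so no 4-cycle contains both a new vertex and a node of $T$. The first hexagon has no chord, because a chord would cut the dissection into two faces. Hence every 4-cycle lies in the dissection or in the added part, and it bounds a face. The last assertion follows from Whitney's theorem on the uniqueness of the embedding~\cite{Whitney} and from the bijectivity of the closure.

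(2) Delete the root edge of the quadrangulation that corresponds to the map, and mark its black end. The result is an irreducible dissection with at least one black inner vertex. The black diagonals of the two merged faces are the two edges that are lost.
\end{proof}

A \emph{leaf} of a binary tree is a node with one edge and two stems. To \emph{remove} it means to replace it and its edge by a stem.

\begin{lem}[removing a leaf]\label{lem:leaf}
Let $T'$ be obtained from $T$ by removing a leaf $a$. If $a$ is black, then $K(T')$ is obtained from $K(T)$ by contracting an edge of $P(T)$ at $a$. If $a$ is white, it is obtained by deleting an edge of $P(T)$. In both cases the remaining edges of $K(T)$ correspond bijectively to the edges of $K(T')$.
\end{lem}

\begin{proof}
Let $p$ be the neighbor of $a$. The walk around $T$ contains five consecutive corners $c_0,\ldots,c_4$ at the nodes $p,a,a,a,p$, with heights $h$, $h-1$, $h+1$, $h+3$, $h+2$. In $T'$ the corners $c_1,c_2,c_3$ are replaced by a stem, and all other corners keep their heights. Put $q_k:=c_4[h-k]$ for $-1\leq k\leq2$. These vertices are the same for $T$ and $T'$, since later copies of $c_1,c_2,c_3$ have height at least $h+5$. By~\eqref{eq:face}, the two stems of $a$ have the faces
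\[
(a,q_0,q_1,q_2)\qquad\text{and}\qquad(a,p,q_{-1},q_0),
\]
and the new stem of $T'$ has the face $(p,q_{-1},q_0,q_1)$.

Consider the search for one of the vertices in~\eqref{eq:face} for any other stem. Heights decrease only by unit steps. So if the search has not ended at $c_0$, then the height sought is below $h$, and among $c_1,\ldots,c_4$ only $c_1$ can end it. In that case the search in $T'$ ends at $q_1$. In all other cases its result is the same in $T$ and $T'$.

Thus the faces for $T'$ arise from those for $T$ by dropping $(a,q_0,q_1,q_2)$ and replacing $a$ by $q_1$ everywhere. This contracts the edge $aq_1$ if $a$ is black, and deletes the edge $q_0q_2$ if $a$ is white.
\end{proof}

\subsection{A coupling of random binary trees}

We now root binary trees at a stem, and we never remove the root node. Fix $y\geq1$. A \emph{black slot} is either empty or a black node with an ordered pair of white slots. A \emph{white slot} is either empty or a white node with an ordered pair of black slots. Rooted binary trees are the non-empty slots.

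Mark black nodes by $z$ and white nodes by $y$. The generating functions of black slots, pairs of black slots, white slots, and pairs of white slots are
\[
\beta:=1+u,\qquad\beta^2,\qquad\omega:=1+y(1+u)^2,\qquad\omega^2,\qquad\text{where }u=z\,\omega^2 .
\]
We regard these as polynomials in $u$. For a polynomial $f$ in $u$ we write $f_k:=[z^k]f(u(z))$.

\begin{lem}[ratios of coefficients]\label{lem:ratios}
For $f\in\{\beta,\omega\}$ and $0\leq l\leq k$ we have $f_{l+1}/f_l\leq(f^2)_{k+1}/(f^2)_k$.
\end{lem}

\begin{proof}
For polynomials with non-negative coefficients, write $f\preceq g$ if $[u^i]f\cdot[u^j]g\geq[u^j]f\cdot[u^i]g$ for all $i<j$. We always have $1\preceq g$. By the Cauchy--Binet formula, the relation is preserved when both sides are multiplied by a polynomial whose coefficients are positive and log-concave. The polynomials $\beta$, $\omega$, and $\omega^2$ are of this kind, because $(2y)^2\geq y(1+y)$.

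The operator $\Lambda f:=\omega^2\,(f-f(0))/u$ therefore preserves $\preceq$. The equation $u=z\omega^2$ gives $f_{k+1}=(\Lambda f)_k$. It follows by induction on $k$ that
\begin{equation}\label{eq:lr}
f\preceq g\quad\Longrightarrow\quad f_{k+1}\,g_k\leq f_k\,g_{k+1}.
\end{equation}
The case $k=0$ is the defining inequality for $(i,j)=(0,1)$.

We have $\beta\preceq\Lambda\beta=\omega^2$, because $4y(1+y)\geq(1+y)^2$. We also have $\omega\preceq\Lambda\omega=\omega\cdot y(2+u)\omega$. By~\eqref{eq:lr} with $g=\Lambda f$, the ratio $f_{k+1}/f_k$ is non-decreasing in $k$ for $f\in\{\beta,\omega\}$. It remains to apply~\eqref{eq:lr} to $f\preceq f^2$.
\end{proof}

For each of the four families, let $\mu_k$ be the distribution on its members with $k$ black nodes that is proportional to $y^{\#\text{white nodes}}$.

\begin{lem}[coupling]\label{lem:coupling}
For each family and each $k\geq0$, the distributions $\mu_{k+1}$ and $\mu_k$ can be coupled such that the second object is obtained from the first by deleting at most four nodes.
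\end{lem}

\begin{proof}
We use induction on $k$, and for each $k$ we treat the families in the order in which they were listed.

For black slots and $k=0$, delete the black node and its at most two children. For $k\geq1$, use the coupling for pairs of white slots with $k-1$ in place of $k$. For white slots and $k\geq1$, use the coupling for pairs of black slots. For white slots and $k=0$, delete the black node and its children, and then delete the remaining white node with probability $1/(1+y)$.

Consider pairs of slots with generating function $f^2$. Let $A_k$ and $B_k=k-A_k$ be the numbers of black nodes in the two slots under $\mu_k$. Then $\Prob[A_k=a]=f_af_{k-a}/(f^2)_k$. Lemma~\ref{lem:ratios} gives $\Prob[A_{k+1}=a]\leq\Prob[A_k=a]$ for all $a\leq k$. So $A_{k+1}$ stochastically dominates $A_k$, and by symmetry $B_{k+1}$ dominates $B_k$. Under the quantile coupling we thus have $A_k\leq A_{k+1}\leq A_k+1$. Given these numbers, use the same object in the slot whose number agrees, and the coupling for single slots in the other.
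\end{proof}

The radius of convergence of $u(z)$ is
\[
\zc(y):=\max_{u>0}\frac{u}{(1+y(1+u)^2)^2}.
\]
It decreases with $y$. For $y=1$ the maximum is attained at $u=(\sqrt7-1)/3$, and $\zc(1)=0.0475\ldots<1/21$. For a tree with $i$ black and $j$ white nodes put $\hat w(T):=\zc(y)^iy^j$. The standard estimate for simply generated trees~\cite[Sec.~VI.7]{FS} gives, uniformly for $1\leq y\leq4/3$ and $k\geq1$,
\begin{equation}\label{eq:levels}
\beta_k\,\zc(y)^k=\Theta(k^{-3/2}),\qquad\omega_k\,\zc(y)^k=\Theta(k^{-3/2}).
\end{equation}

\begin{cor}[shrinking a tree]\label{cor:shrink}
Let $1\leq y\leq4/3$. There is a random procedure that removes leaves, one at a time, from a rooted binary tree with at least one black node, until exactly one black node is left. For every rooted tree $T'$ it satisfies
\[
\sum_{T}\hat w(T)\,\Prob[\text{the procedure started at $T$ passes through }T']\leq m^{O(1)}\,\hat w(T'),
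\]
where $T$ runs over the rooted trees with between $1$ and $m$ black nodes.
\end{cor}

\begin{proof}
Pass from $k+1$ to $k$ black nodes according to the conditional distribution in Lemma~\ref{lem:coupling}, removing the nodes one at a time. Fix the color of the root. A start in $\mu_{k'}$ produces $\mu_k$ at every level $k\leq k'$. By~\eqref{eq:levels}, the weight that arrives at a tree $T'$ at the end of such a passage is therefore $O(m)\,\hat w(T')$. A tree in the middle of a passage is obtained from the tree at its beginning by removing at most three leaves. There are $m^{O(1)}$ ways to put them back, and this changes $\hat w$ by a bounded factor.
\end{proof}

\section{Choice of the weight per vertex}\label{sec:weight}

Fix an integer $M\geq2$. Let $x=x(t)$ and $y=y(t)$ be the total weights of the vertex decorations and of the networks of size at most $M$. These are increasing polynomials in $t$, with $x(0)=0$ and $y(0)=1$. Hence there is a unique $t=\rho=\rho(M)>0$ with
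\begin{equation}\label{eq:critical}
xy=\zc(y).
\end{equation}
We write $x_p$ and $y_p$ for the sums of $\mathrm{size}^p\cdot\text{weight}$ over the same two classes, and we use the same notation for other classes. Truncating the sizes at $M$ allows us to work with finite sums. We only need upper bounds, so we can avoid cycle index sums by rooting every three-connected component.

\begin{prop}[large decorations are rare]\label{prop:moments}
At $t=\rho$ we have $\rho\leq x\leq1/21$ and $1\leq y\leq1.3$. Uniformly in $M$, the number $\rho$ is bounded away from zero, and $x_{4/3}$ and $y_{4/3}$ are bounded.
\end{prop}

\begin{proof}
Let $0<t\leq\rho$. Then $t\leq x\leq xy\leq\zc(1)<1/21$.

\emph{The three-connected components.} By Lemma~\ref{lem:cores}(2) the series $R$ converges at $(x,y)$. We differentiate~\eqref{eq:MS} with respect to $y$. For fixed $x=U(1+U)^2/(V(1+V)^2)$, use the parameter $\log(V(1+V)^2)$. The derivative of $\log y$ is then $1-\frac{2U}{1+3U}-\frac{2V}{1+3V}$. The logarithmic derivative of the last term in~\eqref{eq:MS} is the same expression divided by $1+U+V$. Hence
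\[
\frac{\partial R}{\partial y}=\frac1{(1+xy)^2}+\frac1{(1+y)^2}-1-\frac{(1+U)^2(1+V)^2}{(1+U+V)^4}\leq\frac14 ,
\]
first for $xy<\zc(y)$, and then for $xy=\zc(y)$ by monotone convergence. Every three-connected map has $e-1\geq5$ and $v-2\leq e-1$. Therefore
\begin{equation}\label{eq:Rbounds}
R\leq\frac y{20},\qquad x\frac{\partial R}{\partial x}\leq\frac y4,\qquad\frac{\partial R}{\partial y}\leq\frac14 .
\end{equation}

\emph{Collections.} Consider a finite class of total weight $a<1$ whose members have positive size, and hence weight at most $1/21$. The collections (sets if $\theta=1$, multisets if $\theta=0$) of its members have total weight at most $1/(1-a)$. After normalization, the multiplicities of the members in a collection are independent. A member of weight $w$ has a Poisson multiplicity if $\theta=1$ and a geometric one if $\theta=0$. In both cases the second moment of the multiplicity is at most $w(1+w)/(1-w)^2\leq1.16\,w$.

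\emph{The values of $y$ and $\rho$.} Let $a$ and $b$ be the total weights of the prime networks and of the branches of size at most $M$. The networks with adjacent poles have total weight $(1+y)/2$. So Lemma~\ref{lem:prime} and the decomposition of branches give
\[
a\leq xy^2+R\leq\frac y{21}+\frac y{20},\qquad b\leq x\,\frac{1+y}2\leq\frac1{21}.
\]
If $y\leq4/3$, then $a\leq41/315$, and thus
\begin{equation}\label{eq:ybound}
1+y\leq\frac2{1-a}\leq\frac{630}{274}<2.3 .
\end{equation}
Since $y(t)$ is continuous and $y(0)=1$, it follows that~\eqref{eq:ybound} holds for all $t\leq\rho$. From now on let $t=\rho$. We have $\zc(1.3)/1.3\leq x\leq\rho/(1-b)$, which bounds $\rho$ from below.

\emph{The moments.} For independent non-negative random variables and $1\leq p\leq2$,
\begin{equation}\label{eq:pmoment}
\E\Bigl(\sum_i Z_i\Bigr)^p\leq\sum_i\E Z_i^p+\Bigl(\sum_i\E Z_i\Bigr)^p .
\end{equation}
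To see this, bound the $p$-th power by $\sum_iZ_i\bigl(Z_i^{p-1}+(\sum_{j\neq i}Z_j)^{p-1}\bigr)$ and use Jensen's inequality.

Put $\xi_p:=x_p/x$. We apply the four decompositions (vertex decorations, branches, networks, prime networks) to the sizes. For $p=1$ we use the linearity of expectation, and afterwards, for $p=4/3$, we use~\eqref{eq:pmoment}. In both cases we obtain
\begin{align*}
\xi_p&\leq\frac{1.16}{1-b}\,b_p+O(1),&
b_p&\leq x\,\frac{1+y}2\,\xi_p+\frac x2\,y_p+O(1),\\
y_p&\leq\frac{2\cdot1.16}{1-a}\,a_p+O(1),&
a_p&\leq\Bigl(xy^2+x\frac{\partial R}{\partial x}\Bigr)\xi_p+\Bigl(2xy+\frac{\partial R}{\partial y}\Bigr)y_p+O(1).
\end{align*}
For $p=4/3$ the terms $O(1)$ come from the last term of~\eqref{eq:pmoment}. They are bounded in terms of the first moments and of the sum $\sum e^{4/3}x^{v-2}y^{e-1}$ over rooted three-connected maps. This sum is bounded for the following reason. A tree with $k$ black nodes can be rooted at more than $k$ stems. So by Lemma~\ref{lem:cores}(2), \eqref{eq:levels}, and~\eqref{eq:critical}, the maps with $k+3$ vertices have total weight $O(k^{-5/2})$.

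Inserting $b\leq1/21$, $xy\leq1/21$, \eqref{eq:Rbounds}, and~\eqref{eq:ybound} gives
\[
\xi_p\leq0.06\,\xi_p+0.03\,y_p+O(1),\qquad y_p\leq1.05\,\xi_p+0.93\,y_p+O(1).
\]
Both quantities are finite. The second inequality gives $y_p\leq15\,\xi_p+O(1)$, and then the first gives $\xi_p\leq0.51\,\xi_p+O(1)$. So $\xi_p$ and $y_p$ are bounded, first for $p=1$ and then for $p=4/3$.
\end{proof}

From now on $t=\rho$. We note that the connected planar graphs with at most $M$ vertices have total weight at most $x<1$.

\section{Dismantling planar graphs}\label{sec:dismantling}

A \emph{dismantling of order $m$} assigns to every connected planar graph $G$ with $|G|\leq m$ a random finite walk $H_0,H_1,\ldots$ from $G$ to the graph with no vertices. The \emph{load} of a graph $X$ is
\[
\sum_Gw(G)\,\E\,\#\{s:H_s\cong X\}.
\]
This section proves the following theorem.

\begin{thm}[dismantling]\label{thm:dismantling}
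There is an absolute constant $A$ such that for all $2\leq m\leq M$ there is a dismantling of order $m$ with the following properties.
\begin{enumerate}
\item[(a)] Every graph on the walk from $G$ has at most $|G|$ vertices.
\item[(b)] Every graph on the walk has at most $A\log m$ components.
\item[(c)] The load of every graph $X$ is at most $m^Aw(X)$.
\end{enumerate}
\end{thm}

\subsection{Pieces and decorated trees}

A \emph{piece} of a connected planar graph $G$ is a non-empty vertex set $Z$ with three properties: $G-Z$ is connected, $Z$ has exactly one or two neighbors outside $Z$ (its \emph{attachments}), and every component of $G[Z]$ has a neighbor at every attachment.

Let $B(Z)$ be the graph induced by $Z$ and its attachments, and let $F(Z):=G-Z$. If there are two attachments, we make them adjacent in both graphs. Then $B(Z)$ and $F(Z)$ are connected minors of $G$. Moreover, $G$ is obtained from $F(Z)$ by attaching a vertex decoration of size $|Z|+1$, or by replacing an edge by a network of size $|Z|$.

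\begin{lem}[minimal large pieces]\label{lem:piece}
Let $L\geq1$, and let $G$ be a connected planar graph with more than $3L+2$ vertices. Then $G$ has a piece $Z$ with $|Z|>L$ such that either $|Z|\leq3L+1$, or $B(Z)$ is a decorated core in which every decoration has at most $L$ vertices apart from its root or poles.
\end{lem}

\begin{proof}
Choose an edge $uv$, and sort the components of $G-\{u,v\}$ into three groups according to their neighbors in $\{u,v\}$. Each non-empty group is a piece, so there is a piece with more than $L$ vertices. Let $Z$ be a smallest such piece.

If $G[Z]$ is disconnected, then $Z$ is the union of two smaller pieces, and $|Z|\leq2L$. So assume that $G[Z]$ is connected. Suppose that $Z$ has a single attachment $u$, and choose a neighbor $v\in Z$ of $u$. The components of $G[Z]-v$ form at most two pieces, with attachments $\{v\}$ and $\{u,v\}$. Hence $|Z|\leq2L+1$.

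Otherwise $Z$ is the interior of a prime network, and we apply Lemma~\ref{lem:prime}. Each of the constituent decorations, without its root or poles, is empty or a piece of $G$ smaller than $Z$. Here we use that $G-Z$ connects the two attachments. In the series case this gives $|Z|\leq3L+1$, and the polyhedral case is the second alternative.
\end{proof}

A \emph{decorated tree} $\bT$ is a rooted binary tree $T$ together with an isomorphism class of decorations of size at most $M$ for every vertex and every edge of $P(T)$. Its weight $w(\bT)$ is the product of the weights of the decorations. By~\eqref{eq:critical}, the decorated trees over a given $T$ have total weight
\begin{equation}\label{eq:fibre}
x^{i+3}y^{i+j+2}=x^3y^2\,\hat w(T).
\end{equation}
Let $X(\bT)$ be the decorated core with core $K(T)$, with these decorations on $P(T)$, and with trivial decorations on the cap.

\begin{lem}[recovering the tree]\label{lem:decode}
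A graph $X$ with at most $m$ vertices is isomorphic to $X(\bT)$ for at most $m^{O(1)}$ decorated trees $\bT$. For each of them, $w(X)\leq w(\bT)\leq m^{O(1)}w(X)$.
\end{lem}

\begin{proof}
Specify the vertices $r_1,r_3,r_5$ in $X$. By the fan lemma, a further vertex belongs to the core if and only if it is joined to these three vertices by three paths that meet only in it. This determines the core and the decorations. By Lemma~\ref{lem:cores}(1) there remain $O(m)$ choices for the rooted tree.

An automorphism of $X$ that fixes $r_1,r_3,r_5$ fixes a facial triangle of the core, and hence the entire core. So these automorphisms form the product of the automorphism groups of the decorations. This is a subgroup of $\Aut X$ of index at most $m^3$.
\end{proof}

\subsection{The construction}

We proceed by induction on $m$. Put
\[
L:=m^{4/5},\qquad m':=\lfloor m^{5/6}\rfloor .
\]
Let $m_0$ be a sufficiently large absolute constant, which does not depend on $A$. For $m\leq m_0$ we delete all edges and then all vertices; this satisfies (a)--(c) if $A$ is large. Now let $m>m_0$, so that $m'\geq10L+7$, and assume that a dismantling of order $m'$ is given.

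To \emph{dispose of} a component with at most $m'$ vertices means to run the dismantling of order $m'$ on it, with fresh randomness, while the other components stay unchanged. To \emph{erase} a non-trivial decoration of a core means to detach it by Lemma~\ref{lem:walks}(2), to put the trivial decoration in its place, and to dispose of the detached copy.

If $|G|\leq m'$, we dispose of $G$. Otherwise we first make room: seven times, we contract an edge at a vertex of degree at most five. By Lemma~\ref{lem:walks}(1) this takes at most $70$ steps. Call the resulting connected graph $G_0$.

The walk now proceeds in rounds. Round $j$ starts from a connected graph $G_j$. If $|G_j|\leq m'$, we dispose of $G_j$ and stop. Otherwise we choose a piece $Z$ as in Lemma~\ref{lem:piece}, put $F:=F(Z)$ and $B:=B(Z)$, and do the following.
\begin{enumerate}
\item[(i)] Walk from $G_j$ to $F\sqcup B$, using Lemma~\ref{lem:walks}(2) and adding at most two edges. If $|B|\leq m'$, dispose of $B$ and end the round.
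\item[(ii)] Otherwise $B$ is a decorated core with decorations of size at most $L+1$. By Lemma~\ref{lem:cores}(2) its core is some $P(T)$ with two additional edges. Erase the decorations of these edges, delete the two edges, and add the cap. Root $T$ at a stem. The current graph is now $F\sqcup X(\bT)$ for a decorated tree $\bT$.
\item[(iii)] Run the procedure of Corollary~\ref{cor:shrink} on $T$, independently of $F$ and of the decorations, and follow it in the graph according to Lemma~\ref{lem:leaf}. For a white leaf, erase the decoration of the edge in question and delete the edge. For a black leaf $a$, erase the decorations of $a$ and of the edge in question, and contract the edge by Lemma~\ref{lem:walks}(1). All other decorations stay on their vertices and edges. So after each removal the graph is again of the form $F\sqcup X(\bT')$.
\item[(iv)] When one black node is left, the graph $P(T')$ has four vertices and at most six edges. So $|X(\bT')|\leq10L+7\leq m'$. Dispose of $X(\bT')$.
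\end{enumerate}
In every case the round ends with $G_{j+1}:=F$. There are at most $m$ rounds. All choices other than the random ones are made by a fixed rule.

During a round there are never more than $|G_j|+7$ vertices: two come from detaching $B$, three from the cap, and two from detaching a decoration. A disposal does not increase the number of vertices. This proves (a). Outside the disposals the number of components is bounded by an absolute constant, and during a disposal it is at most $2+A\log m'$. This proves (b), if $A$ is large.

\subsection{The load}

Call a set $\mathcal J$ of random times \emph{light} if
\[
\sum_Gw(G)\,\E\,\#\{s\in\mathcal J:H_s\cong X\}\leq m^{O(1)}w(X)\qquad\text{for all }X.
\]
In this subsection the implied constants do not depend on $A$. We use two rules.

\begin{lem}[propagation of lightness]\label{lem:rules}
\begin{enumerate}
\item[(1)] Let $\mathcal J$ be light. Suppose that every $s\in\mathcal J'$ is assigned a time $s^*\in\mathcal J$ such that $H_{s^*}$ is a modification of $H_s$, and that each $s^*$ is used at most $m^{O(1)}$ times. Then $\mathcal J'$ is light.
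\item[(2)] Suppose that the starting times of some of the disposals form a light set. Then so do their ending times, and these disposals contribute at most $m^{O(1)}(m')^Aw(X)$ to the load of each graph $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:mod}.

For (2), a disposal starts from a graph $Y\sqcup N$, where $N$ is the component to be disposed of and $Y$ has at most two components. The weighted expected number of starts with a given pair $(Y,N)$ is at most $m^{O(1)}w(Y\sqcup N)\leq m^{O(1)}w(Y)w(N)$. The disposal ends at $Y$, and $\sum_Nw(N)<1$. So the ending times are light. By property (c) for $m'$, the contribution to the load of $X$ is at most
\[
m^{O(1)}(m')^A\sum_{Y\sqcup H\cong X}w(Y)w(H).
\]
There are at most $(m+1)^2$ ways to choose the components of $Y$ in $X$, so~\eqref{eq:split} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dismantling}]
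It remains to prove (c). We show that all times outside the disposals, including their starting and ending times, form a light set.

\emph{The beginning.} The time $0$ is light. The graph $G$ is a modification of every graph on the walk from $G$ to $G_0$, since this walk has bounded length. So these times are light as well.

\emph{The starts of the rounds.} Let $\sigma_j(X)$ be the total weight of the graphs $G$ for which $G_j$ is defined and isomorphic to $X$. We have just seen that $\sigma_0\leq\kappa w$ for some $\kappa=m^{O(1)}$. Suppose that $\sigma_j\leq\kappa w$.

A graph $G_j$ with $G_{j+1}\cong F$ is obtained from $F$ by inserting a decoration of size more than $L$ at one of $O(m)$ vertices or oriented edges. By Proposition~\ref{prop:moments} and Markov's inequality, the decorations of size between $L$ and $M$ have total weight $O(L^{-4/3})$. The product rule therefore gives
\[
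\sigma_{j+1}(F)\leq\kappa\,w(F)\cdot O(mL^{-4/3})=\kappa\,w(F)\cdot O(m^{-1/15})\leq\kappa\,w(F),
\]
since $m>m_0$. So $\sigma_j\leq\kappa w$ for all $j$. As there are at most $m$ rounds, the starts of the rounds form a light set.

\emph{Parts (i) and (ii).} These consist of a bounded number of single steps, detachments, and disposals. The graph before a step or a detachment is a modification of every graph that occurs in it. So a bounded number of applications of Lemma~\ref{lem:rules} shows that all times of (i) and (ii) outside the disposals are light.

\emph{The checkpoints of part (iii).} A \emph{checkpoint} is the end of (ii), or the end of the operations that belong to the removal of one leaf. At a checkpoint the state is described by a pair $(F,\bT)$. The ends of (ii) are light. So, by Lemma~\ref{lem:decode}, the weighted expected number of rounds in which (iii) starts from a given pair $(F,\bT)$ is at most
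\begin{equation}\label{eq:source}
m^{O(1)}\,w(F)\,w(\bT).
\end{equation}

For an upper bound we may start (iii) with the weight~\eqref{eq:source} from \emph{all} pairs $(F,\bT)$ in which $T$ has between $1$ and $m$ black nodes. Under this measure and given $T$, the decorations are independent, each with distribution proportional to $w$. The sequence of trees does not depend on the decorations, and it alone determines which decorations are dropped and where the others are placed. So the surviving decorations are again independent with the same distributions.

By~\eqref{eq:fibre} and Corollary~\ref{cor:shrink}, the weighted expected number of checkpoints with a given pair $(F,\bT')$ is therefore at most
\[
m^{O(1)}\,w(F)\,\frac{w(\bT')}{\hat w(T')}\sum_T\hat w(T)\,\Prob[T\text{ passes through }T']\leq m^{O(1)}\,w(F)\,w(\bT').
\]
Now sum over the pairs for which $F\sqcup X(\bT')$ is a given graph, using Lemma~\ref{lem:decode} and~\eqref{eq:split}. This shows that the checkpoints form a light set.

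\emph{The remaining times.} Between two consecutive checkpoints there are at most two erasures, followed by the deletion or the contraction of one edge. For the erasures we apply Lemma~\ref{lem:rules} a bounded number of times, starting from the preceding checkpoint. For the contraction we apply Lemma~\ref{lem:rules}(1) with the \emph{following} checkpoint, which is a modification of every graph in the contraction by Lemma~\ref{lem:walks}(1). The disposal in (iv) starts at a checkpoint.

Thus all times outside the disposals are light. By Lemma~\ref{lem:rules}(2), the load of $X$ is at most
\[
m^{C_0}(m')^Aw(X)\leq m^{C_0+5A/6}\,w(X),
\]
where $C_0$ is an absolute constant that does not depend on $A$. Choosing $A\geq6C_0$ completes the induction.
\end{proof}

\section{Mixing time}\label{sec:mixing}

Both chains are irreducible and aperiodic for $n\geq5$. Since the constants $C$ can be enlarged, we may assume that $n$ is large. We choose $M:=n^2$. Let $W_n$ be the total weight of all planar graphs with $n$ vertices. For both chains, the stationary distribution of the isomorphism class is $\pi=w/W_n$.

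\subsection{Functions of the isomorphism class}

\begin{lem}[total weight]\label{lem:Wn}
We have $W_n\geq n^{-O(1)}$.
\end{lem}

\begin{proof}
By~\eqref{eq:levels} and~\eqref{eq:fibre}, the decorated trees with $n$ black nodes have total weight $\Theta(n^{-3/2})$. Each of them has $O(n)$ decorations, and by Proposition~\ref{prop:moments} the mean size of a decoration is bounded. By Markov's inequality, half of the weight is carried by trees with $|X(\bT)|\leq m$, for some $m=O(n)$. We have $m\leq M$ since $n$ is large.

By Lemma~\ref{lem:decode}, the connected planar graphs with between $n$ and $m$ vertices thus have total weight at least $n^{-O(1)}$. In the dismantling of order $m$, the walk from each of these graphs visits a graph with exactly $n$ vertices. Theorem~\ref{thm:dismantling}(c) gives $n^{-O(1)}\leq m^AW_n$.
\end{proof}

\begin{prop}[invariant functions]\label{prop:invariant}
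For both chains, inequality~\eqref{eq:poincare} holds with $\kappa=n^{O(1)}$ for all functions $f$ that depend only on the isomorphism class.
\end{prop}

\begin{proof}
Let $G$ and $G'$ be independent with distribution $\pi$. We construct a random sequence of planar graphs with $n$ vertices from $G$ to $G'$, in which consecutive graphs are isomorphic or differ in one edge. We show that the expected number of visits to each class $X$ is at most $n^{O(1)}\pi(X)$. This implies the proposition, since every possible transition has probability at least $n^{-4}$:
\[
\E|f(G)-f(G')|\leq\sum_Xn^{O(1)}\pi(X)\cdot n^4\,\E\bigl[\,|f(X_1)-f(X)|\bigm|X_0\cong X\bigr]=n^{O(1)}\Dir(f).
\]

\emph{The two ends.} Delete the edges at a vertex $a$ of degree at most five in $G$, and then those at a vertex $b$ of degree at most five in $G-a$. Next join $a$ to one vertex in every component of $G-\{a,b\}$. We obtain the isolated vertex $b$ and a connected graph $H_0$ with $n-1$ vertices.

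The graph $G$ is a modification of $H_0$ and of each of the $O(n)$ graphs on this walk. By Lemma~\ref{lem:mod}, the walk visits each class $X$ at most $n^{O(1)}\pi(X)$ times on average, and the distribution of $H_0$ is at most $n^{O(1)}w/W_n$. In the same way we obtain $H_0'$ from $G'$.

\emph{The middle part.} Let $H_0,\ldots,H_\tau$ and $H'_0,\ldots,H'_{\tau'}$ be independent walks from the dismantling of order $n$. On the grid $\{0,\ldots,\tau\}\times\{0,\ldots,\tau'\}$ define
\[
D(r,s):=|H_r|+|H'_s|-(n-1).
\]
The values of $D$ at neighboring points differ by at most one. We have $D\geq0$ on the sides $r=0$ and $s=0$. By Theorem~\ref{thm:dismantling}(a), we have $D\leq0$ on the sides $r=\tau$ and $s=\tau'$.

We claim that a self-avoiding grid path with $|D|\leq1$ leads from $(0,\tau')$ to $(\tau,0)$. If not, then by planar duality a path with horizontal, vertical, and diagonal steps, on which $|D|\geq2$, joins the first two sides to the last two. Along this path $D$ changes by at most two per step, so it cannot change sign. This is a contradiction.

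To each point $(r,s)$ of the grid path associate the graph $H_r\sqcup H'_s$, completed to $n$ vertices by at most two isolated vertices. This sequence leads from $H_0$ to $H_0'$, each with one isolated vertex added, and consecutive graphs are isomorphic or differ in one edge.

By independence and Theorem~\ref{thm:dismantling}(c), the expected number of visits to a class $X$ is at most
\[
\frac{n^{O(1)}}{W_n^2}\sum w(H)\,w(H').
\]
Here the sum runs over the pairs in which $H$ and $H'$ have at most $A\log n$ components each, and $H\sqcup H'$ is $X$ with at most two isolated vertices removed. By~\eqref{eq:split} and Lemma~\ref{lem:mod}, the sum is at most $2^{2A\log n}n^{O(1)}w(X)$. So the expected number of visits is at most $n^{O(1)}\pi(X)/W_n$, and Lemma~\ref{lem:Wn} completes the proof.
\end{proof}

\subsection{Labels and the proofs of the main theorems}

\begin{lem}[relabeling]\label{lem:relabel}
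Let $G$ be a uniform labeled planar graph with $n$ vertices. For every function $f$ and every permutation $\sigma$ of the labels, $\E|f(G)-f(\sigma G)|\leq n^{O(1)}\Dir(f)$, where $\Dir$ refers to the edge dynamics.
\end{lem}

\begin{proof}
The uniform distribution is invariant under relabeling, and $\sigma$ is a product of fewer than $n$ transpositions. So it suffices to treat a transposition $(a\,b)$.

Choose a vertex $c\notin\{a,b\}$ of degree at most seven, and delete its edges. A vertex can be moved onto an isolated vertex: join the two by an edge, and run the walk of Lemma~\ref{lem:walks}(1) without its last step. In this way move $a$ to $c$, then $b$ to $a$, and then $c$ to $b$. Finally restore the edges at $c$, with the roles of $a$ and $b$ exchanged.

This is a walk of length $O(n)$ from $G$ to $(a\,b)G$ that changes only edges. Each labeled graph on it determines $G$, once we know $c$, the neighbors of $c$ in $G$, and the current phase of the walk. So each labeled graph is visited $n^{O(1)}$ times by all these walks together, and the claim follows as in Proposition~\ref{prop:invariant}.
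\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
For the unlabeled chain, Proposition~\ref{prop:invariant} is inequality~\eqref{eq:poincare} with $\kappa=n^{O(1)}$. For the labeled chain, let $\bar f$ be the average of $f$ over all relabelings. Then $\Dir(\bar f)\leq\Dir(f)$ by convexity, and $\E|f(G)-\bar f(G)|\leq n^{O(1)}\Dir(f)$ by Lemma~\ref{lem:relabel}. Applying Proposition~\ref{prop:invariant} to $\bar f$ gives~\eqref{eq:poincare} with $\kappa=n^{O(1)}$ in this case too. So both chains have conductance at least $n^{-O(1)}$, which implies the theorem.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:labeled} and~\ref{thm:unlabeled}]
By Section~\ref{sub:chains} and the preceding proof, the second largest eigenvalue of either chain is at most $1-n^{-O(1)}$. It remains to bound the smallest eigenvalue.

Starting from a state $G$, isolate five vertices one after the other, each of degree at most five in the remaining graph. Then build $K_5$ minus an edge on them. This gives a walk $G=G^0,\ldots,G^l$ with $l\leq34$. The chain stays at $G^l$ with probability at least $n^{-2}$, so we put $G^{l+1}:=G^l$. Taking an alternating sum shows that
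\[
|f(G)|\leq\sum_{i=0}^{l}\bigl|f(G^i)+f(G^{i+1})\bigr|.
\]
Every state lies on at most $n^{O(1)}$ of these walks, and the stationary distribution is uniform. Hence $\E f(X_0)^2\leq n^{O(1)}\,\E(f(X_0)+f(X_1))^2$. For an eigenfunction with eigenvalue $\lambda$, the last expectation equals $2(1+\lambda)\,\E f(X_0)^2$. So $\lambda\geq-1+n^{-O(1)}$.

There are at most $2^{n^2}$ states. After $s$ transitions, the total variation distance to the uniform distribution is therefore at most $2^{n^2}(1-n^{-O(1)})^s$, from every initial state~\cite{SJ}. This proves both theorems.
\end{proof}

\section{Conclusion}

Table~\ref{tab:summary} collects the results, together with the points at which the labeled and the unlabeled case differ.

\begin{table}[!ht]
\begin{center}
\begin{tabular}{|c||c|c|}
\hline
 & labeled planar graphs & unlabeled planar graphs\\
\hline\hline
acceptance of a planar proposal & $1$ & $\min\{1,|\Aut G'|/|\Aut G|\}$\\
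\hline
weight of an isomorphism class & $\rho^{|G|}/|\Aut G|$ & $\rho^{|G|}$\\
multiplicities in a collection & Poisson & geometric\\
\hline
conductance & $\geq n^{-C}$ & $\geq n^{-C}$\\
mixing time & $\leq n^{C}\log(1/\varepsilon)$ & $\leq n^{C}\log(1/\varepsilon)$\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab:summary}The edge dynamics on planar graphs with $n$ vertices.}
\end{table}

The true order of the mixing time remains open. The proof also does not cover two neighboring cases. For graphs on a surface of positive genus, a substitute for the closure of Section~\ref{sec:cores} is needed. For outerplanar graphs, the results of~\cite{BFKV} give the decorations of size more than $L$ a total weight of order $L^{-1/2}$, which is too large for the argument of Section~\ref{sec:dismantling}. In this respect it is the large three-connected component of a random planar graph~\cite{GNR} that makes the recursion work.

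\end{document}
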